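\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\x}{\boldsymbol{x}}
\newcommand{\bc}{\boldsymbol{c}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Every compact set has optimal polynomial meshes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof, using only linear algebra, of the theorem of Dai and
Prymak that convex bodies in $\R^d$ have optimal polynomial meshes. The proof
makes no use of convexity and covers all compact subsets of $\R^d$ and $\C^d$.
\end{abstract}

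\maketitle

\section{Introduction}\label{sec:intro}

Write $\|f\|_E:=\max_{\x\in E}|f(\x)|$, and let $\Pi_n^d$ be the space of
polynomials in $d$ variables, with complex coefficients, whose total degree does
not exceed $n$. Finite subsets $Y_1,Y_2,\dots$ of a compact set
$\Omega\subset\C^d$ are called \emph{optimal polynomial meshes} if
\[
 \#Y_n\le C_1n^d\qquad\text{and}\qquad
 \|Q\|_\Omega\le C_2\|Q\|_{Y_n}\quad\text{for all }Q\in\Pi_n^d,
\]
with $C_1$ and $C_2$ independent of $n$. If no nonzero polynomial vanishes on
$\Omega$, then at least $\dim\Pi_n^d=\binom{n+d}{d}$ points are needed, so the
order $n^d$ cannot be lowered. Polynomial meshes were introduced by Calvi and
Levenberg~\cite{CL} as a tool for discrete least squares approximation.

Kro\'o~\cite{Kr11} constructed optimal meshes on convex polytopes and conjectured
that all convex bodies in $\R^d$ have them. Star-like and smooth domains were
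treated in~\cite{Kr13,Pi}. The planar case of the conjecture was proved by
Kro\'o~\cite{Kr19}, and again by Prymak~\cite{Pr}. Dai and Prymak~\cite{DP} then
proved it in all dimensions, with $C_2=2$ and $C_1=C_1(d)$. Their argument
combines a Bernstein-type estimate in Dubiner's metric, a volume estimate for the
balls of that metric, and a construction of fast decreasing polynomials. Outside
the convex setting, optimal meshes have recently been found on uniformly perfect
subsets of $\R$~\cite{PV} and on quasicircles in $\C$~\cite{PPV}. For general
compact sets, the best bound we know of in the literature is $O((n\log n)^d)$
points, due to Bloom, Bos, Calvi and Levenberg~\cite[Prop.~23]{BBCL}.

The purpose of this note is to give an elementary proof of the following result.

\begin{theorem}\label{thm:main}
Let $\Omega$ be a convex body in $\R^d$ or, more generally, any nonempty compact
subset of $\C^d$. For each integer $n\ge1$ there is a set $Y\subset\Omega$ of at
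most $2(d+4)^dn^d$ points such that
\begin{equation}\label{eq:main}
 \|Q\|_\Omega\le2\|Q\|_Y\quad\text{for all }Q\in\Pi_n^d.
\end{equation}
\end{theorem}

\noindent For convex bodies and real polynomials this is
\cite[Theorem~1.1]{DP}, with an explicit constant. For general sets it removes
the logarithm from the bound of~\cite{BBCL}.

The closest earlier approach is that of Bos and Vianello~\cite[Lemma~2.2]{BV} and
Prymak~\cite[Section~4]{Pr}. It yields a mesh once the Christoffel functions of
degrees $n$ and $2n$ are known to be comparable, and in~\cite{Pr} this is verified
for Lebesgue measure on a planar convex body by a geometric analysis of the
boundary. Our contribution is to let the measure vary: the comparison holds for a
discrete measure obtained by nearly maximizing a scale-invariant quotient of two
Gram determinants. Varying a Gram determinant by adding or exchanging point
masses is a standard device in the theory of optimal designs~\cite{KW,Fe}, where
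quotients of determinants also occur~\cite{Ki}. We reduce the norming constant by
passing to a power of $Q$, as in~\cite{BBCL}. No result from these works is
assumed below.

Section~\ref{sec:outline} states the two steps of the argument, and
Sections~\ref{sec:gram}--\ref{sec:meshes} contain the proofs.

\section{Outline of the proof}\label{sec:outline}

Until the last paragraph of Section~\ref{sec:meshes} we assume that
\begin{equation}\label{eq:norm}
 \Omega\subset\{\x:\max_i|x_i|\le1\},\quad
 \text{and no nonzero polynomial vanishes on }\Omega.
\end{equation}
Every compact set with nonempty interior in $\R^d$ or in $\C^d$, in particular
every convex body, satisfies~\eqref{eq:norm} after a dilation, and dilations do
not affect Theorem~\ref{thm:main}.

Let $V_m$ be the space of polynomials of degree less than $m$ \emph{in each
variable}, and let $\bv_m(\x)$ be the column vector of the $m^d$ monomials that
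span it. By a \emph{measure} we always mean a finite sum
$\mu=\sum_jw_j\delta_{\x_j}$ of point masses with $\x_j\in\Omega$ and $w_j\ge0$;
the total mass is arbitrary. With $^*$ denoting the conjugate transpose, put
\[
 \|p\|_\mu^2:=\int|p|^2\,d\mu,\qquad
 G_m(\mu):=\int\bv_m\bv_m^*\,d\mu,\qquad
 D_m(\mu):=\det G_m(\mu).
\]
The Gram determinant $D_m(\mu)$ is positive exactly when $\|\cdot\|_\mu$ is a norm
on $V_m$. In particular, $D_{2n}(\mu)>0$ implies $D_n(\mu)>0$. When $D_m(\mu)>0$,
we define the reciprocal of the Christoffel function by
\begin{equation}\label{eq:K}
 K_m(\mu,\x):=\max_{p\in V_m,\ \|p\|_\mu=1}|p(\x)|^2 .
\end{equation}
It is positive, since $V_m$ contains the constants.

The first step is an inequality between determinants, proved in
Section~\ref{sec:gram}. It holds because $V_{2n}$ is the sum of $2^d$ copies of
$V_n$, each multiplied by a monomial.

\begin{theorem}\label{thm:det}
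Let $\Omega$ satisfy~\eqref{eq:norm} and let $n\ge1$. Every measure $\mu$ with
$D_{2n}(\mu)>0$ satisfies
\[
 R(\mu):=\frac{D_{2n}(\mu)}{D_n(\mu)^{2^d}}\le1.
\]
\end{theorem}

So $R$ can be nearly maximized. If $K_{2n}$ were much larger than $K_n$ at some
point, then a suitable mass placed there would increase $R$ by a large factor.
This gives the second step, proved in Section~\ref{sec:doubling}.

\begin{theorem}\label{thm:doubling}
Let $\Omega$ satisfy~\eqref{eq:norm} and let $n\ge1$. There is a measure $\nu$,
supported on at most $2(2n)^d$ points, such that $D_{2n}(\nu)>0$ and
\begin{equation}\label{eq:doubling}
 K_{2n}(\nu,\x)\le2^{d+3}K_n(\nu,\x)\quad\text{for all }\x\in\Omega.
\end{equation}
\end{theorem}

In Section~\ref{sec:meshes} we check that the support of such a measure is the
required mesh.

\begin{remark}
For $0<\eps\le1$, the constant $2$ in~\eqref{eq:main} can be replaced by $1+\eps$
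if $C(d)(n/\eps)^d$ points are allowed. It suffices to take
$k=\lceil(d+3)/(2\log_2(1+\eps))\rceil$ in Section~\ref{sec:meshes}.
\end{remark}

\begin{remark}
The proof in~\cite{DP} also describes the meshes geometrically, as maximal
separated sets in Dubiner's metric. The present proof gives no such description.
\end{remark}

\section{Gram determinants}\label{sec:gram}

We first record two classical identities.

\begin{lemma}\label{lem:identities}
If $D_m(\mu)>0$, then
\begin{equation}\label{eq:trace}
 \int K_m(\mu,\x)\,d\mu(\x)=m^d.
\end{equation}
Moreover, for $\x\in\Omega$ and any real $t$ such that $\mu+t\delta_{\x}$ is a
measure,
\begin{equation}\label{eq:update}
 D_m(\mu+t\delta_{\x})=\bigl(1+tK_m(\mu,\x)\bigr)D_m(\mu).
\end{equation}
\end{lemma}

\begin{proof}
Let $G:=G_m(\mu)$ and $\bu:=G^{-1/2}\bv_m$, so that $\int\bu\bu^*\,d\mu=I$. Each
$p\in V_m$ has the form $\bc^*\bu$, and $\|p\|_\mu$ equals the Euclidean length
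$|\bc|$. By the Cauchy--Schwarz inequality, $K_m(\mu,\x)=|\bu(\x)|^2$. Taking the
trace of $\int\bu\bu^*\,d\mu=I$ gives~\eqref{eq:trace}. For~\eqref{eq:update},
write
\[
 G_m(\mu+t\delta_{\x})=G^{1/2}\bigl(I+t\,\bu(\x)\bu(\x)^*\bigr)G^{1/2}
\]
and note that the middle factor has eigenvalues $1+t|\bu(\x)|^2,1,\dots,1$.
\end{proof}

The next proof is the usual argument for Fischer's inequality
(see~\cite[Section~7.8]{HJ}), combined with the bound $|x_i|\le1$.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
We work in $V_{2n}$ with the norm $\|\cdot\|_\mu$. By Gram--Schmidt
orthogonalization, the Gram determinant of a list of vectors, taken in any order,
is the product of the squared distances from each vector to the span of its
predecessors. Thus, if $e_1,\dots,e_r$ are the monomials of $V_n$ and $h_i$ is the
distance from $e_i$ to the span of $e_1,\dots,e_{i-1}$, then
$D_n(\mu)=h_1^2\cdots h_r^2$.

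List the monomials of $V_{2n}$ in $2^d$ consecutive blocks $ge_1,\dots,ge_r$, one
for each $g=x_1^{n\gamma_1}\cdots x_d^{n\gamma_d}$ with
$\gamma_1,\dots,\gamma_d\in\{0,1\}$. Every monomial of $V_{2n}$ appears exactly
once. Let $q_i$ be the element of the span of $e_1,\dots,e_{i-1}$ nearest to $e_i$.
Then $gq_i$ lies in the span of the predecessors of $ge_i$. Since $|g|\le1$ on
$\Omega$,
\[
 \|ge_i-gq_i\|_\mu\le\|e_i-q_i\|_\mu=h_i.
\]
Hence each of the $2^d$ blocks contributes a factor of at most
$h_1^2\cdots h_r^2=D_n(\mu)$ to $D_{2n}(\mu)$.
\end{proof}

\section{Doubling of the Christoffel function}\label{sec:doubling}

We take a near maximizer of $R$, delete one of its point masses, and compare the
result with the measures obtained by adding a mass elsewhere.

\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
Put $N:=2(2n)^d$. Let $\M$ be the set of measures
$\mu=\sum_{j=1}^Nw_j\delta_{\x_j}$ with $D_{2n}(\mu)>0$; zero weights and repeated
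points are allowed. By~\eqref{eq:norm}, the vectors $\bv_{2n}(\x)$, $\x\in\Omega$,
span $\C^{(2n)^d}$. Unit masses at $(2n)^d$ points for which these vectors form a
basis give an element of $\M$, so $\M$ is nonempty. By Theorem~\ref{thm:det},
\[
 0<S:=\sup_{\mu\in\M}R(\mu)\le1.
\]
Fix $\mu=\sum_{j=1}^Nw_j\delta_{\x_j}\in\M$ with $R(\mu)>\frac23S$.

By~\eqref{eq:trace}, the $N$ numbers $w_jK_{2n}(\mu,\x_j)$ have sum $N/2$. Choose
$j$ with $w_jK_{2n}(\mu,\x_j)\le\frac12$ and set $\nu:=\mu-w_j\delta_{\x_j}$.
By~\eqref{eq:update},
\[
 D_{2n}(\nu)\ge\tfrac12D_{2n}(\mu)>0\qquad\text{and}\qquad D_n(\nu)\le D_n(\mu).
\]
Therefore $R(\nu)\ge\frac12R(\mu)>\frac13S$.

Now let $\x\in\Omega$ and $t>0$. Since $\nu$ is a sum of $N-1$ point masses,
$\nu+t\delta_{\x}$ belongs to $\M$. Using~\eqref{eq:update} again, we get
\[
 \frac{1+tK_{2n}(\nu,\x)}{\bigl(1+tK_n(\nu,\x)\bigr)^{2^d}}
 =\frac{R(\nu+t\delta_{\x})}{R(\nu)}\le\frac{S}{R(\nu)}<3.
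\]
For $t=2^{-d}/K_n(\nu,\x)$ this reads
\[
 1+\frac{K_{2n}(\nu,\x)}{2^dK_n(\nu,\x)}<3\,(1+2^{-d})^{2^d}<3e<9,
\]
and~\eqref{eq:doubling} follows.
\end{proof}

\section{Optimal meshes}\label{sec:meshes}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that~\eqref{eq:norm} holds. Put $k:=\lceil(d+3)/2\rceil$ and $m:=kn$.
Let $\nu$ be given by Theorem~\ref{thm:doubling} with $m$ in place of $n$, and let
$Y$ be its support. Then
\[
 \#Y\le2(2kn)^d\le2(d+4)^dn^d.
\]

We now argue as in~\cite[Lemma~2.2]{BV}. Let $Q\in\Pi_n^d$ and $\x\in\Omega$, and
choose $p\in V_m$ with $\|p\|_\nu=1$ and $|p(\x)|^2=K_m(\nu,\x)$. The product
$Q^kp$ has degree less than $2m$ in each variable, so it lies in $V_{2m}$.
By~\eqref{eq:K} and~\eqref{eq:doubling},
\begin{align*}
 |Q(\x)|^{2k}K_m(\nu,\x)=|(Q^kp)(\x)|^2
 &\le K_{2m}(\nu,\x)\,\|Q^kp\|_\nu^2\\
 &\le2^{d+3}K_m(\nu,\x)\,\|Q\|_Y^{2k}.
\end{align*}
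Hence $|Q(\x)|\le2^{(d+3)/(2k)}\|Q\|_Y\le2\|Q\|_Y$. After a dilation, this proves
the theorem for every compact set with nonempty interior in $\R^d$ or in $\C^d$,
and in particular for every convex body.

Finally, let $\Omega\subset\C^d$ be an arbitrary nonempty compact set, and put
$L:=2(d+4)^dn^d$. The closed $1/s$-neighborhood $\Omega_s$ of $\Omega$ in $\C^d$,
$s=1,2,\dots$, has nonempty interior. So there are points
$\x_{1,s},\dots,\x_{L,s}\in\Omega_s$, not necessarily distinct, such that
\[
 \|Q\|_\Omega\le\|Q\|_{\Omega_s}\le2\max_{1\le j\le L}|Q(\x_{j,s})|
 \quad\text{for all }Q\in\Pi_n^d.
\]
Along a subsequence of the indices $s$, each $\x_{j,s}$ converges to a point
$\x_j\in\Omega$. Passing to the limit for each fixed $Q$ gives~\eqref{eq:main} with
$Y=\{\x_1,\dots,\x_L\}$.
\end{proof}

\end{document}
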